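\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\mathfrak m}
\newcommand{\sG}{\mathsf G}
\newcommand{\sB}{\mathsf B}
\newcommand{\sU}{\mathsf U}
\newcommand{\cell}{\mathcal B_N}
\newcommand{\pret}{\mathrm{pret}}
\newcommand{\ext}{\mathrm{ext}}
\DeclareMathOperator*{\Lim}{Lim}

\title{Eisenstein Triples in Dense Sets and Rado's Criterion for Non-Diagonal Conics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every set of positive upper multiplicative density contains distinct $x,y,z$ with $x^2-xy+y^2=z^2$. More generally, for non-diagonal ternary quadratic forms in general position with two square discriminants, we show that density regularity, partition regularity and Rado's condition are equivalent. This extends results of Frantzikinakis, Host, Klurman and Moreira from pairs of variables to all three. The proof rests on a triple recurrence theorem for arbitrary multiplicative systems, whose main ingredient is an entropy argument on the affine group.
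\end{abstract}

\maketitle

\section{Introduction}

We call a polynomial equation \emph{partition regular} if every finite coloring of $\N$ leaves a solution in distinct integers inside one color class. Rado \cite{Rado} decided which linear equations have this property. For homogeneous quadratic equations in three variables, the best known being the Pythagorean equation of Erd\H os and Graham, the general theorems in the literature control only two of the variables. Frantzikinakis and Host \cite{FH} showed that
\begin{equation}\label{eis}
x^2-xy+y^2=z^2
\end{equation}
always has a solution with $x$ and $y$ of the same color. Frantzikinakis, Klurman and Moreira \cite{FKM1,FKM2} reached many more pairs, including Pythagorean ones.

Leng, McNamara and Mountakis \cite{LMM} recently brought a third variable under control by allowing an extra factor: they solve $x^2+y^2w^2=z^2$ in one color. Averaging over $w$ lets them discard the weakly mixing part of a triple correlation. In this paper we handle such correlations with no extra factor.

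\begin{thm}\label{thm:eis}
Every set of positive upper multiplicative density contains distinct $x,y,z$ satisfying \eqref{eis}. More generally, it contains the three sides of a scalene triangle with angle $\theta$, for any $\theta\in(0,\pi)$ with $\cos\theta\in\Q\setminus\{0\}$.
\end{thm}

The right angle is a true exception. As Bergelson observed (see \cite{FKM1}), the set $\{n:\|n^2\alpha\|_{\R/\Z}>1/3\}$ has positive multiplicative density for suitable $\alpha$ and contains no Pythagorean triple. Theorem~\ref{thm:eis} is a case of the following classification.

\begin{thm}\label{thm:rado}
Let $\mathcal F=ax^2+by^2+cz^2+dxy+exz+fyz$ be a nondegenerate integer form with $abc\neq0$ and $(d,e,f)\ne(0,0,0)$. Suppose that the discriminants
\[
d^2-4ab,\qquad e^2-4ac,\qquad f^2-4bc
\]
are nonzero and that at least two of them are squares. The following are equivalent.
\begin{enumerate}
\item The equation $\mathcal F=0$ is partition regular.
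\item $\mathcal F$ vanishes at one of $(1,1,1)$, $(1,1,0)$, $(1,0,1)$, $(0,1,1)$.
\item If $A\subseteq\N$ has upper multiplicative density $\delta>0$ and $\e>0$, then there are distinct $x,y,z\in\N$ with $\mathcal F(x,y,z)=0$ such that $\{k:kx,ky,kz\in A\}$ has upper multiplicative density at least $\delta^3-\e$.
\end{enumerate}
\end{thm}

Random sets show that $\delta^3$ is best possible. Diagonal forms are outside the scope of this paper, so we prove nothing about $x^2+y^2=z^2$ or $x^2+y^2=2z^2$.

We work with a parametrization of the conic. Its relevant properties are collected in the next definition.

\begin{defn}\label{def:good}
A triple $(Q_1,Q_2,Q_3)$ of integer binary quadratic forms is \emph{good} if the following hold.
\begin{enumerate}
\item \emph{Factorization.} The product $Q_1Q_2Q_3$ has no repeated factor, and $Q_1$ and $Q_2$ split into linear factors over $\Q$.
\item \emph{Powers.} For every $d\geq1$, the forms $Q_1^d,Q_2^d,Q_3^d$ are linearly independent.
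\end{enumerate}
\end{defn}

By the Furstenberg correspondence, our results reduce to a statement about multiplicative actions. In it, $F^{\ext}$ denotes the projection of $F$ onto the exact factor, which is defined in Section~\ref{sec:notation}.

\begin{thm}\label{thm:main}
Let $(Q_1,Q_2,Q_3)$ be good and let $v_0\in\Z^2$ be a zero of none of the $Q_j$. Let $(T_r)$ be a multiplicative action on $(X,\mu)$, and let $F_1,F_2,F_3\colon X\to[-1,1]$ be measurable. For every $\e>0$, every open cone containing $v_0$ contains some $v\in\Z^2$ with
\[
\int_X\prod_{j=1}^3T_{Q_j(v)}F_j\,d\mu\ \geq\ \int_X\prod_{j=1}^3T_{Q_j(v_0)}F_j^{\ext}\,d\mu-\e .
\]
\end{thm}

The appendix deduces Theorems~\ref{thm:eis} and~\ref{thm:rado} from this. To prove Theorem~\ref{thm:main}, we split $F_1$ into three parts.

The pretentious part gives the main term, essentially as in \cite{FM,LMM}. The second part comes from nilsequences. Twisting the other two functions by it produces operators that commute only up to phases. The $L!$ orderings of a product of $L$ of them turn out to be almost orthogonal, so the twisted average has small norm. This is the one place where the condition on powers is used.

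The remaining part is Gowers uniform. We show that $F_2$ and $F_3$ may be replaced by functions of zero entropy along the unipotent group fixing a root of $Q_1$. Along that group the uniform part behaves like a sequence of fair coins, so it cannot correlate with them.

\subsection{Related results}

Chow, Lindqvist and Prendiville \cite{CLP} proved Rado's criterion for diagonal quadratic equations in at least five variables. The three-variable problem is surveyed by Frantzikinakis \cite{Fra}, who discusses the non-diagonal family $ax^2+by^2+dxy=az^2$ for pairs of variables.

For Pythagorean triples, results in all three variables have been obtained for special colorings. The case of two colors is due to Heule, Kullmann and Marek \cite{HKM}, and Leng \cite{Leng} recently gave a proof that reduces it to pair correlations. Level sets of multiplicative functions were treated in \cite{FKM1} and by Azevedo and Moreira \cite{AM}. Pretentious systems were treated by Frantzikinakis and Mountakis \cite{FM}.

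Several ideas below are borrowed. The choice of residues in Section~\ref{sec:exact} follows \cite{FM,LMM}. That the Pinsker factor governs multiple correlations goes back to \cite{DL,RW}. Our proof of this fact adapts the sampling argument of Katz and Trevisan \cite{KT} and uses Shearer's inequality as in \cite{DFR}. Claim~\ref{cl:info} is a known inequality from information theory \cite{RZ}. The iteration proving Proposition~\ref{prop:entropy} is in the spirit of Austin's sated extensions \cite{Aus}.

\subsection{Statement of AI use}
This paper, including its proofs, was produced by an AI model. It has not been refereed.

\subsection{Notation and Preliminaries}\label{sec:notation}

The upper multiplicative density of $A$ is $\limsup_K|A\cap\Phi_K|/|\Phi_K|$, where $(\Phi_K)$ is a fixed multiplicative F\o lner sequence in $\N$. A \emph{multiplicative action} is a measure-preserving action of $\Q^\times$ in which $-1$ acts trivially, and we write $T_rF=F\circ T_r$. Its spectral measures live on the group $\mathcal M$ of even characters $f$ of $\Q^\times$. For a bounded Borel function $\theta$ on $\mathcal M$, we write $\theta(T)$ for the corresponding operator.

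We call $f\in\mathcal M$ \emph{pretentious} if, for some primitive Dirichlet character $\chi$ and some $t\in\R$, the function $h_f(n)=f(n)\overline{\chi(n)}n^{-it}$ makes
\[
\mathbb D_f(y)^2=\sum_{p>y}\frac{1-\operatorname{Re}h_f(p)}p
\]
finite. The pair $(\chi,t)$ is then unique. Otherwise $f$ is \emph{aperiodic}, and it has mean zero on every arithmetic progression \cite{DD}. A pretentious $f$ is \emph{exact} if $h_f(p)=1$ for all but finitely many $p$. The spectral projections of $F$ onto the pretentious and the exact characters are $F^{\pret}$ and $F^{\ext}$.

The \emph{product topology} on $\Q$ is that of simultaneous convergence in $\R$ and in every $\Q_p$. Exact characters are continuous for it, so
\begin{equation}\label{rigid}
\|T_rF^{\ext}-F^{\ext}\|_2\to0\quad\text{as $r\to1$ in the product topology.}
\end{equation}

Fix $v_0$. A \emph{cell} is a family of sets
\[
\cell=\{v\in a+W\Z^2:\ \|v/N-v_0\|_\infty\le\eta\},\qquad N\to\infty.
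\]
At any moment finitely many integer forms $R$ with $R(v_0)\neq0$ are under discussion, and $\eta$ is so small that each has constant sign on the cell. The cell has \emph{level} $y$ if the primes dividing $W$ are exactly the primes $p\le y$, and $\nu_p(W)\ge\nu_p(R(a))+y$ for all these $p$ and $R$. A statement holds \emph{for deep cells} if it holds whenever $\eta$ is small enough and the level is large enough in terms of $\eta$.

We quote two facts about quadratic forms $R,R'$ of nonzero discriminant.

\smallskip
\noindent\textbf{(A) Aperiodicity} \cite[Theorems 2.5 and 9.7]{FH}, \cite[Theorem 3.1]{FKM2}. If $R$ splits, $R'$ is coprime to $R$, and $f$ is aperiodic, then $\E_{v\in\cell}f(R'(v)/R(v))\to0$ for every cell.

\smallskip
\noindent\textbf{(B) Concentration} \cite[Lemma 2.5]{KMPT}, \cite[Propositions 4.8--4.9]{FKM2}; see also \cite[Propositions 2.1--2.2]{FM}. Let $f$ be pretentious, and choose the sign of $R$ so that $R(v_0)>0$. For a cell of level $y$ put $c=\gcd(R(a),W)$ and
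\[
\theta_R(f)=f(c)\,\chi\Bigl(\frac{R(a)}c\Bigr)\Bigl(\frac{N^2R(v_0)}c\Bigr)^{it}\exp\Bigl(i\operatorname{Im}\sum_{y<p\le N}\frac{\omega_R(p)h_f(p)}p\Bigr),
\]
where $\omega_R(p)$ counts the projective roots of $R$ modulo $p$. If $y$ is large in terms of $f$ and $R$, then
\[
\limsup_{N\to\infty}\E_{v\in\cell}|f(R(v))-\theta_R(f)|\ll_{R,v_0}|t|\eta+\eta^{-2}\bigl(\mathbb D_f(y)+y^{-1/2}\bigr).
\]

\smallskip
The factor $\eta^{-2}$ accounts for restricting the cited averages to a cell. Now let $V$ be a unitary representation of $\Q_{>0}$, extended by $V_{-1}=I$, and let $\rho$ be a vector with pretentious spectral measure. By (B) and dominated convergence, for each $\e>0$ and for deep cells,
\begin{equation}\label{conc}
\limsup_{N\to\infty}\E_{v\in\cell}\|V_{R(v)}\rho-\theta_R(V)\rho\|^2\le\e .
\end{equation}

Finally, $H$ denotes Shannon entropy. A sequence in a countable set \emph{tends to infinity} if it eventually leaves every finite subset.

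\section{Proof of main theorem}

After a linear change of variables, we may assume that $Q_1(m,n)$ is a constant multiple of $mn$.

\subsection{An Entropy Argument on the Affine Group}\label{sec:entropy}

Let $\mathcal O\subset\Q(w)$ be the ring of rational functions regular at $w=0$, and let $\m=w\mathcal O$. Let $\sG$ be the countable group of $2\times2$ matrices over $\mathcal O$ that are congruent to the identity modulo $\m$. Later $w$ will become a rational number close to $0$ in the product topology.

Let $\sB\le\sG$ consist of the matrices $\left(\begin{smallmatrix}q&h\\0&1\end{smallmatrix}\right)$. We identify them with the affine maps $(q,h)\colon t\mapsto qt+h$. Let $\sU\le\sB$ be the normal subgroup with $q=1$. For a quadratic form $Q$ put $Q^g=(Q\circ g)/\det g$.

A \emph{process} is a random triple of uniformly bounded functions $Z_1,Z_2,Z_3\colon\sG\to\R$, with $|Z_2|,|Z_3|\le1$, such that $Z_j(g)$ depends only on the form $Q_j^g$. Put
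\[
c(g)=\E\,Z_1(g)Z_2(g)Z_3(g).
\]

\begin{prop}\label{prop:entropy}
Suppose that for every $g\in\sG$, and every continuous function $\Psi$ of finitely many of the variables $Z_1(ug)$, $u\in\sU\setminus\{1\}$, with $|\Psi|\le1$, we have
\begin{equation}\label{mart}
|\E\,Z_1(g)\Psi|\le\e .
\end{equation}
Then $\sup_{g\in\sG}c(g)\ge-\e$.
\end{prop}

We begin with generalities. Let a countable amenable group $\Gamma$ act on the right on the random variables of a probability space, written $Y\mapsto Y^\gamma$, and put $Y^K=(Y^\gamma)_{\gamma\in K}$. Call a finite-valued $Y$ \emph{null} if $\inf_KH(Y^K)/|K|=0$, the infimum being over finite nonempty sets $K$.

Each element of a finite set $\Phi$ lies in exactly $|K|$ of the sets $K\gamma$ with $\gamma\in K^{-1}\Phi$. So Shearer's inequality gives
\begin{equation}\label{shearer}
H(Y^\Phi)\le\frac{|K^{-1}\Phi|}{|K|}\,H(Y^K).
\end{equation}
Thus a null variable has $H(Y^\Phi)=o(|\Phi|)$ along every left F\o lner sequence. It follows that the null variables are the finite-valued variables measurable with respect to a $\sigma$-algebra $\Pi_\Gamma$, the Pinsker algebra. This algebra is invariant under any measure-preserving group that contains $\Gamma$ as a normal subgroup.

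\begin{claim}\label{cl:pinsker}
Let $Y_0,\dots,Y_k$ be bounded, with $\E(Y_0\mid\Pi_\Gamma)=0$. If $\gamma_{i,n}\to\infty$ for each $1\le i\le k$, then $\E\,Y_0\prod_{i=1}^kY_i^{\gamma_{i,n}}\to0$.
\end{claim}

\begin{proof}
We may assume that $Y_1,\dots,Y_k$ are finite-valued and bounded by $1$. It suffices to show that any weak limit $D$ of the products is $\Pi_\Gamma$-measurable. Pass to a subsequence along which the sets $K_n=\{\gamma_{1,n},\dots,\gamma_{k,n}\}$ are disjoint and the Ces\`aro means of the products converge to $D$ in $L^2$.

Fix $\kappa\in(0,1)$. Let $\Delta\subseteq\Gamma$ contain each element independently with probability $\kappa$, independently of everything else. Put
\[
D_\gamma=\frac1M\sum_{n\le M}\kappa^{-|K_n|}1_{K_n\gamma\subseteq\Delta}\prod_iY_i^{\gamma_{i,n}\gamma}.
\]
Given the $Y_i^\gamma$, the summands are independent with variance at most $\kappa^{-k}$. Hence $\|D_\gamma-D^\gamma\|_2=o_{M\to\infty}(1)$, uniformly in $\gamma$. If $\tau$ is not an atom of $D$, then $1_{D_\gamma>\tau}$ predicts $1_{D^\gamma>\tau}$ with error probability $o_{M\to\infty}(1)$.

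Take $\Phi$ with $|\bigcup_{n\le M}K_n\Phi|\le2|\Phi|$. Given $\Delta$, the predictions for all $\gamma\in\Phi$ depend only on the values of the $Y_i$ on $\Delta\cap\bigcup_{n\le M}K_n\Phi$. This set has expected size at most $2\kappa|\Phi|$. By Fano's inequality,
\[
H\bigl((1_{D>\tau})^\Phi\bigr)\le\bigl(O(\kappa)+o_{M\to\infty}(1)\bigr)|\Phi|.
\]
Letting $M\to\infty$ and then $\kappa\to0$ shows that $1_{D>\tau}$ is null.
\end{proof}

\begin{claim}\label{cl:info}
Let $Y_1,\dots,Y_n$ be real martingale differences bounded by $C$, let $J$ be finite-valued, and let $a_i$ be real functions with $|a_i|\le1$. Then $|\E\sum_iY_ia_i(J)|\le C\sqrt{2nH(J)}$.
\end{claim}

\begin{proof}
For a fixed value $j$, put $S_j=\sum_iY_ia_i(j)$. Hoeffding's lemma gives $\E e^{\lambda S_j}\le e^{\lambda^2C^2n/2}$ for all real $\lambda$. By Jensen's inequality,
\[
\lambda\,\E(S_j\mid J=j)\le\log\E(e^{\lambda S_j}\mid J=j)\le\tfrac12\lambda^2C^2n-\log\mathbb P(J=j).
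\]
Average over $j$ and optimize in $\lambda$.
\end{proof}

We now describe how the forms move. For $s\in\m$ put $g_s=\left(\begin{smallmatrix}1&0\\s&1\end{smallmatrix}\right)$. Every $g\in\sG$ is a scalar times $g_sb$ with $b\in\sB$, where $s=g_{21}/g_{11}$ is the \emph{slope} of $g$.

Put $P_j(s)=Q_j(1,s)$. Then $P_1$ is a multiple of $s$. The polynomials $P_2$ and $P_3$ are quadratics with distinct nonzero roots and no root in common. We have
\[
Q_j^{g_s}(t,1)=P_j(s)t^2+P_j'(s)t+\tfrac12P_j''.
\]
Comparing the discriminant and the two leading coefficients gives
\begin{equation}\label{frame}
Q_j^{g_s}=Q_j^{g_{s_0}b_j(s)},\qquad b_j(s)=\Bigl(\frac{P_j(s)}{P_j(s_0)},\ \frac{P_j'(s)-P_j'(s_0)}{2P_j(s_0)}\Bigr).
\end{equation}
For $j=2,3$ we have $b_j(s)\in\sB$ for all $s,s_0\in\m$. For $j=1$ this holds when $s_0\ne0$ and $s\in s_0(1+\m)$.

Call a process \emph{stationary} if its law is invariant under $Z_j(g)\mapsto Z_j(gb)$ for all $b\in\sB$. Then $\sB$ acts on its random variables, and $c(g)$ depends only on the slope of $g$. By \eqref{frame} with $s_0=0$, the laws of $Z_2(g)$ and $Z_3(g)$ do not depend on $g$. Put
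\[
Z_1'=Z_1,\qquad Z_j'(g)=\E(Z_j(g)\mid\Pi_\sU)\quad(j=2,3).
\]
Since $\Pi_\sU$ is $\sB$-invariant, $Z'$ is again a stationary process. Let $c'$ be its correlation function.

\begin{claim}\label{cl:generic}
If $Z$ is stationary and $s_0\in\m\setminus\{0\}$, then $c(g_s)-c'(g_s)\to0$ as $s\to\infty$ in $s_0(1+\m)$.
\end{claim}

\begin{proof}
Apply \eqref{frame} and change one factor at a time. It then suffices to show that
\begin{equation}\label{goal}
\E\prod_{i=1}^3Y_i^{b_i(s)}\to0
\end{equation}
whenever the $Y_i$ are real and bounded and $\E(Y_j\mid\Pi_\sU)=0$ for one $j\in\{2,3\}$. We may take $|Y_i|\le1$.

For $i\ne l$, the dilation part of $b_i(s)b_l(s)^{-1}$ is a nonconstant rational function of $s$, so this element tends to infinity. By Claim~\ref{cl:pinsker} for $\sB$, we may assume that the two variables $Y_i$ with $i\neq j$ are $\Pi_\sB$-measurable. By approximation we may assume that they are null. Given $\delta>0$, choose a finite $K\subset\sB$ with $H(Y_i^K)\le\delta|K|$ for both.

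Let $\sigma$ be an indeterminate, and regard $b_i=b_i(\sigma)$ as an affine map over $\Q(w)(\sigma)$. Let $\Lambda$ be the group generated by the two conjugates $b_i^{-1}\sB b_i$, $i\ne j$. It is metabelian, hence amenable. Substituting $\sigma=s$ maps it homomorphically into $\sB$.

Put $K_i=b_i^{-1}Kb_i$, and choose a finite $\Phi\subset\Lambda$ with $|K_i^{-1}\Phi|\le2|\Phi|$ for both $i\neq j$. By stationarity, the left side of \eqref{goal} equals
\begin{equation}\label{avg}
\frac1{|\Phi|}\sum_{\lambda\in\Phi}\E\prod_{i=1}^3Y_i^{b_i(s)\lambda(s)}.
\end{equation}
For $i\ne j$, the restriction of $\lambda\mapsto Y_i^{b_i(s)\lambda(s)}$ to any right translate of $K_i$ has the law of $Y_i^K$. As in \eqref{shearer}, the array
\[
J=\bigl(Y_i^{b_i(s)\lambda(s)}\bigr)_{i\ne j,\ \lambda\in\Phi}
\]
therefore has entropy at most $4\delta|\Phi|$, for every $s$.

We next show that $\Lambda$ spreads out the translates of $Y_j$. By \eqref{frame}, elements of $b_i^{-1}\sB b_i$ have the form
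\[
t\mapsto qt+(q-1)\frac{P_i'(\sigma)}{2P_i(\sigma)}+\frac{k}{P_i(\sigma)},\qquad q,k\in\Q(w).
\]
So every $\lambda\in\Lambda$ has the form $(q,\psi(\sigma))$, where $q\in1+\m$ and $\psi$ is regular at the roots of $P_j$. A direct computation gives $b_j\lambda b_j^{-1}=(q,h(\sigma))$ with
\[
h=\text{constant}+\frac{P_j\psi-\frac12(q-1)P_j'}{P_j(s_0)}.
\]
Suppose $h$ is constant in $\sigma$. At the two roots of $P_j$, the derivative $P_j'$ takes opposite nonzero values, so $q=1$. Then $P_j\psi$ is constant and vanishes at a root, so $\psi=0$. Hence $h(s)\to\infty$ for every $\lambda\neq1$.

Now let $\lambda\ne\lambda'$ lie in $\Phi$. Translating by $(b_j(s)\lambda(s))^{-1}$ turns $Y_j^{b_j(s)\lambda(s)}$ into $Y_j$. It turns $Y_j^{b_j(s)\lambda'(s)}$ into the translate of a fixed variable $Y_j^{(q,0)}$ by an element $(1,h(s)/q)\in\sU$ that tends to infinity.

Take a sequence $s\to\infty$ along which the joint law of all the variables in \eqref{avg} converges. Apply Claim~\ref{cl:pinsker} for $\sU$ to monomials. In the limit, each variable $Y_j^{b_j\lambda}$ then has conditional mean zero given the other $|\Phi|-1$. By Claim~\ref{cl:info}, the limit of \eqref{avg} is at most $\sqrt{8\delta}$ in absolute value. Since $\delta$ was arbitrary, \eqref{goal} follows.
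\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:entropy}]
Let $c_0=\sup_gc(g)$. Both \eqref{mart} and the bound $c\le c_0$ survive right translations, mixtures and limits in law. So, after averaging right translates over a left F\o lner sequence of $\sB$, we may assume that $Z$ is stationary.

For a stationary process $Z$, let $\widetilde Z$ be a limit in law of
\[
g\longmapsto Z'(g\,b\,g_w),
\]
where $b$ is uniform in the sets of a left F\o lner sequence of $\sB$. This process is stationary and satisfies \eqref{mart}, because $Z_1'=Z_1$.

Let $\sG_+$ be the set of $g$ whose slope is congruent modulo $\m^2$ to $lw$ for some integer $l\ge0$. For such $g$, the slope of $gbg_w$ lies in $(l+1)w(1+\m)$, so $gbg_w\in\sG_+$. This slope is an injective function of $b(1/w)$, and the stabilizer of $1/w$ has infinite index in $\sB$. Therefore the slope tends to infinity in probability along the F\o lner sequence. By Claim~\ref{cl:generic}, if $c\le c_0$ on $\sG_+$, then the same holds for the correlation function of $\widetilde Z$.

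On the other hand, for $j=2,3$,
\[
\E\,\widetilde Z_j(1)^2=\E\,Z_j'(1)^2=\E\,Z_j(1)^2-\|Z_j(1)-Z_j'(1)\|_2^2 .
\]
Iterate $Z\mapsto\widetilde Z$. The decrements are summable. So for any $\delta>0$ we reach a stationary process which satisfies \eqref{mart}, has $c(1)\le c_0$, and has $Z_2(1)Z_3(1)$ within $\delta$ in $L^1$ of some $\sU$-null variable $Y$ with $|Y|\le1$.

Let $C$ bound $Z_1$, and choose $K\subset\sU$ with $H(Y^K)\le\delta^2|K|$. By stationarity,
\[
\E\,Z_1(1)Y=\frac1{|K|}\sum_{u\in K}\E\,Z_1(u)Y^u .
\]
Order $K$, and subtract from each $Z_1(u)$ its conditional expectation given the earlier ones. By \eqref{mart}, this changes each term by at most $\e$. By Claim~\ref{cl:info}, what remains is at most $3C\delta$ in absolute value. Hence $c_0\ge c(1)\ge-\e-4C\delta$. Let $\delta\to0$.
\end{proof}

\subsection{Reduction to the Exact Factor}\label{sec:exact}

For a good triple $\mathbf R=(R_1,R_2,R_3)$ that does not vanish at $v_0$, and a cell, write
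\[
I_N(\mathbf R;F_1,F_2,F_3)=\E_{v\in\cell}\int_X\prod_{j=1}^3T_{R_j(v)}F_j\,d\mu .
\]

\begin{claim}\label{cl:exact}
The projection $F\mapsto F^{\ext}$ is a conditional expectation. Moreover, fix bounded $F_1,F_2,F_3$, finitely many triples $\mathbf R$, and $\e>0$. For all small $\eta$ there is a random residue $a$, taking finitely many values and giving cells of width $\eta$ and of one arbitrarily large level, such that for each $\mathbf R$,
\[
\limsup_{N\to\infty}\Bigl|\E_a\,I_N(\mathbf R;F_1^{\pret},F_2,F_3)-\int_X\prod_jT_{R_j(v_0)}F_j^{\ext}\,d\mu\Bigr|\le\e .
\]
\end{claim}

\begin{proof}
Let $L_1,\dots,L_r$ be the primitive linear factors of the forms involved, up to sign. After $\eta$, choose successively large parameters $y_0<y_1<\dots<y_r=y$ and $K$. Let $q_1,\dots,q_r$ be independent, with $q_i$ uniform in
\[
\Bigl\{\prod_{y_{i-1}<p\le y_i}p^{\alpha_p}:1\le\alpha_p\le K\Bigr\}.
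\]
Put $W=\prod_{p\le y}p^{K+y}$. By the Chinese remainder theorem, choose $a$ such that
\[
a\equiv v_0\ (\mathrm{mod}\ p^{K+y})\ \ (p\le y_0),\qquad
p\nmid a\ \text{ and }\ \nu_p(L_i(a))=\nu_p(q_i)\ \ (y_{i-1}<p\le y_i).
\]
We take $y_0$ larger than all contents and nonzero resultants of the irreducible factors. Then the cell has level $y$, and $\gcd(R_j(a),W)$ is a constant times $c_j=\prod_{L_i\mid R_j}q_i$. Within one triple the forms are coprime, so $c_1,c_2,c_3$ are independent. Since $R_1$ and $R_2$ split, $c_1$ and $c_2$ are nonempty products.

Below, $\approx$ denotes an error that our choices make as small as we like once $N$ is large. Statements about $f$ are made outside a set that is small for the spectral measures of the $F_j$.

The conductor of $\chi$ has only prime factors at most $y_0$. So for $j=1,3$, the formula in (B) gives
\[
m_j(f):=\theta_{R_j}(f)\overline{\theta_{R_2}(f)}=\Theta_j(f)\,h_f(c_j/c_2),
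\]
where $|\Theta_j|=1$ and $\Theta_j$ does not depend on the $q_i$. There are two cases.
\begin{itemize}
\item If $f$ is exact, then $h_f(p)=1$ for $p>y_0$, and the formula gives $m_j(f)=f(R_j(v_0)/R_2(v_0))$.
\item If $f$ is pretentious but not exact, then each interval $(y_{i-1},y_i]$ contains a prime with $h_f(p)\ne1$. So $\E\,h_f(q_i)\approx0$ when $K$ is large.
\end{itemize}

By \eqref{conc}, $T_{R_1(v)/R_2(v)}F_1^{\pret}\approx m_1(T)F_1^{\pret}$ for most $v\in\cell$. By (A) and \eqref{conc},
\begin{equation}\label{pair}
\E_{v\in\cell}T_{R_3(v)/R_2(v)}F_3\approx m_3(T)F_3^{\pret}.
\end{equation}
Invariance of $\mu$ now gives, for each value of $a$,
\[
I_N(\mathbf R;F_1^{\pret},F_2,F_3)\approx\int_Xm_1(T)F_1^{\pret}\cdot F_2\cdot m_3(T)F_3^{\pret}\,d\mu .
\]
Only the first factor depends on $c_1$. Averaging over $c_1$ replaces it by $T_{R_1(v_0)/R_2(v_0)}F_1^{\ext}$. After that, only the third factor depends on $c_2$, and averaging over $c_2$ replaces it by $T_{R_3(v_0)/R_2(v_0)}F_3^{\ext}$.

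Averaging \eqref{pair} over $a$ also shows that $F_3^{\ext}$ is a limit of convex combinations of translates of $F_3$, for any bounded $F_3$. So $F\mapsto F^{\ext}$ is a positive orthogonal projection that fixes constants, and hence a conditional expectation. It commutes with $T$. We may therefore replace $F_2$ by $F_2^{\ext}$ as well.
\end{proof}

\subsection{Removing the Nilsequences}\label{sec:nil}

Call $F\in L^2(\mu)$ \emph{negligible} if, for every good triple $\mathbf R$ not vanishing at $v_0$ and every $\e>0$, deep cells satisfy
\[
\limsup_{N\to\infty}\ \sup_{|F_2|,|F_3|\le1}|I_N(\mathbf R;F,F_2,F_3)|\le\e .
\]
The negligible functions form a closed subspace $\mathcal C$, invariant under $T$ and under conjugation. We will show that aperiodic functions orthogonal to $\mathcal C$ are Gowers uniform.

Fix a nonprincipal ultrafilter on $\N$. Let $\Lim_Yb(Y)$ be the limit along it, in $M$, of $\frac1{\log M}\int_M^{M^2}b(Y)\,dY/Y$. This mean is invariant under $Y\mapsto rY$.

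Let $\Omega$ be the Loeb space obtained as the ultraproduct of the spaces $X\times[M,M^2]$, with these logarithmic weights. Write its points as $\omega=(x,Y)$. Let $X'$ be the Loeb space of triples $(x,Y,n)$ with $n$ uniform in $[Y]=\{1,\dots,\lfloor Y\rfloor\}$, and let $T$ act on the coordinate $x$. The formula
\[
\pi F(x,Y,n)=F(T_nx)
\]
defines an isometry $\pi\colon L^2(X)\to L^2(X')$ that commutes with $T$ and respects products. We write $\pi^*$ for its adjoint. By Fubini's theorem for Loeb measures, a function $G$ on $X'$ has restrictions $G_\omega$ to the fibers $[Y]$.

We use the symbol calculus of Green, Tao and Ziegler \cite[Appendix E]{GTZ}. Nilsequences are understood in their sense: the nilmanifold is standard and the polynomial sequence is nonstandard. Functions of \emph{degree $0$} are sums of products of a periodic function of standard period with a Lipschitz function of $n/Y$.

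For each $d\geq1$ there is a $\Q$-vector space $\Sigma_d$ of \emph{symbols}, which is unchanged when $Y$ is multiplied by a standard constant. Every nilsequence $\phi$ of degree $d$ with a vertical frequency has a symbol, and the following hold.
\begin{itemize}
\item[(S1)] Symbols add under products and change sign under conjugation. For $r\in\Q_{>0}$, the symbol of $\phi(r\,\cdot)$ is $r^d$ times that of $\phi$.
\item[(S2)] If the symbol is zero, then $\phi$ has lower degree on $[Y]$. Otherwise $\phi$ is orthogonal on $[Y]$ to all functions of lower degree.
\item[(S3)] Such $\phi$ span a uniformly dense subspace of the nilsequences of degree $d$.
\end{itemize}
For $d=1$ these facts are elementary: the symbol of $e^{2\pi i\alpha n}$ is $\alpha$ modulo $\Q+O(1/Y)$.

Let $M_\xi\subset L^2[Y]$ be the closed span of the nilsequences with symbol $\xi\in\Sigma_d$. These spaces are pairwise orthogonal, and each is a module over the functions of degree $0$. Fix $F\in L^2(\mu)$ and $d\ge1$. For $\xi\ne0$, let $F_\omega^\xi$ be the projection of $(\pi F)_\omega$ onto $M_\xi$, and put
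\[
\rho(\omega,\xi)=\E_{n\in[Y]}|F^\xi_\omega(n)|.
\]

A \emph{family} is a function $\phi_\omega(n)=b(\omega)\Phi(g_\omega(n)\Gamma)$ on $X'$ of the following kind. The coefficient $b$ is bounded and measurable. The function $\Phi$ is a fixed Lipschitz function with a vertical frequency on a fixed nilmanifold of degree $d$. The sequence $g_\omega$ is an ultralimit of measurable choices of polynomial sequences. Let $\xi_\phi(\omega)$ be the symbol.

We record why $\rho$ is measurable. The event that two families have equal symbols is measurable. For $d\geq 2$ it says that the product of one associated nilcharacter with the conjugate of the other has nonzero $U^d$ norm, and for $d=1$ it is a Diophantine condition. Next, the projection of $\pi F$ onto the closed span of the families agrees with the fiberwise projection. Otherwise, selecting a nilsequence in each fiber would give a family that correlates with the remainder. This projection is a limit of finite sums of families, and $F_\omega^\xi$ is obtained by keeping the terms with symbol $\xi$.

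So $\rho$ is measurable and is supported on the symbols of countably many families. We close this collection under the substitutions $\phi\mapsto\phi_{(T_rx,r'Y)}(n/r)$ for $r,r'\in\Q_{>0}$. Let $\mathcal H$ be the $L^2$ space of the resulting pairs $(\omega,\xi)$ with $\xi\ne0$, using counting measure in $\xi$. Then $\|\rho\|_{\mathcal H}\le\|F\|_2$. The formulas
\[
V_r\varphi(x,Y,\xi)=\varphi(T_rx,Y,r^d\xi),\qquad S_r\varphi(x,Y,\xi)=\varphi(x,rY,\xi)
\]
define commuting unitary representations of $\Q_{>0}$ on $\mathcal H$.

\begin{claim}\label{cl:tight}
The spectral measure of $\rho$ with respect to $V$ is pretentious.
\end{claim}

\begin{proof}
Since $M_\xi$ is a module over the functions of degree $0$, projection onto it commutes with restriction to subintervals and to progressions. Restricting to subintervals shows that $\|S_r\rho-\rho\|\to0$ as $r\to1$ in $\R$. Restricting to multiples of $p$ and using (S1) gives
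\[
S_{1/p}V_p\rho(\omega,\xi)=\E_{n\in[Y/p]}|F_\omega^\xi(pn)|.
\]
The functions $(p1_{p\mid n}-1)/\sqrt{p-1}$ are orthonormal on $[Y]$. Apply Bessel's inequality to $|F^\xi_\omega|$, sum over $\xi$, and integrate over $\omega$. This gives the Elliott-type bound
\[
\sum_p\frac{\|S_{1/p}V_p\rho-\rho\|^2}{p-1}\le\|F\|_2^2 .
\]
By the continuity above and Bochner's theorem, the joint spectral measure of $\rho$ for $(V,S)$ lives on pairs $(f,r\mapsto r^{it})$. The last display then says that $\sum_p|f(p)p^{-it}-1|^2/p<\infty$ almost everywhere.
\end{proof}

\begin{claim}\label{cl:cycle}
Let $\phi$ be a family with $|\phi|\le1$, and let $\delta>0$. Suppose that $\xi_\phi(\omega)\neq0$ and $\rho(\omega,\xi_\phi(\omega))\ge\delta$ wherever $\phi_\omega\ne0$. Then $\pi^*\phi$ is negligible.
\end{claim}

\begin{proof}
Fix a good triple $\mathbf R$, and define operators on $L^2(X')$ by
\[
\mathcal A_vG=T_{R_1(v)/R_3(v)}\phi\cdot T_{R_2(v)/R_3(v)}G,\qquad\mathcal A=\E_{v\in\cell}\mathcal A_v .
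\]
Then $I_N(\mathbf R;\pi^*\phi,F_2,F_3)=\int\mathcal A(\pi F_2)\cdot\pi F_3$. So it suffices to make $\|\mathcal AG\|_2$ small for all $|G|\le1$. For every $L\geq1$, Jensen's inequality gives
\[
\|\mathcal AG\|_2^{2L}\le\|(\mathcal A^*\mathcal A)^LG\|_2 .
\]

Let $\mathbf v=(v_1,v_1',\dots,v_L,v_L')$ be uniform in $\cell^{2L}$. For a permutation $\alpha$ of $\{1,\dots,L\}$, multiply the operators $\mathcal A_{v_l'}^*\mathcal A_{v_l}$ in the order $\alpha$. The product has the form $G\mapsto\Psi_\alpha\cdot T_rG$, where $r$ does not depend on $\alpha$. For every $\alpha$, its average over $\mathbf v$ is $(\mathcal A^*\mathcal A)^L$. Hence
\begin{equation}\label{factorial}
\|\mathcal AG\|_2^{4L}\le\E_{\mathbf v}\|\E_\alpha\Psi_\alpha\|_2^2\le\frac1{L!}+\max_{\alpha\ne\alpha'}\E_{\mathbf v}\Bigl|\int\Psi_\alpha\overline{\Psi_{\alpha'}}\Bigr| .
\end{equation}
We show that for fixed $L$ the last term is as small as we like for deep cells and large $N$. Since $(L!)^{-1/4L}\to0$, this proves the claim.

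Translate by $\prod_lR_3(v_l)R_2(v_l')$. Then $\Psi_\alpha$ becomes a product of two factors for each $l$, namely a translate of $\phi$ by
\[
R_1(v_l)R_3(v_l')\prod_{k\text{ before }l}R_2(v_k)R_3(v_k')\prod_{k\text{ after }l}R_3(v_k)R_2(v_k'),
\]
and a translate of $\overline\phi$ by the same expression with $R_3(v_l)R_1(v_l')$ in front. Thus $\Psi_\alpha\overline{\Psi_{\alpha'}}$ is a product of $4L$ translates of $\phi$ or $\overline\phi$, by polynomials $r_1(\mathbf v),\dots,r_{4L}(\mathbf v)$.

Each $r_i$ is specified by a word that assigns one of $R_1,R_2,R_3$ to each of the $2L$ variables. By the condition on powers in Definition~\ref{def:good}, distinct words give linearly independent polynomials $r_i^d$. Since $\alpha\ne\alpha'$, some $l$ has different sets of predecessors in the two orders. So some word occurs exactly once.

Fix $\omega=(x,Y)$. By (S1) and (S2), the integral over its fiber vanishes unless all factors are nonzero and
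\begin{equation}\label{relation}
\sum_{i=1}^{4L}\pm|r_i(\mathbf v)|^d\,\xi_i=0,\qquad\text{where }\xi_i=|r_i(\mathbf v)|^{-d}\,\xi_\phi(T_{r_i(\mathbf v)}x,Y).
\end{equation}
In that case $\xi_i\ne0$ and $V_{r_i(\mathbf v)}\rho(\omega,\xi_i)\ge\delta$ for every $i$.

Let $\mathbf u$ be an independent copy of $\mathbf v$. Apply Claim~\ref{cl:tight} and \eqref{conc} to one variable at a time. This shows that $\E\|V_{r_i(\mathbf v)}\rho-V_{r_i(\mathbf u)}\rho\|^2$ is as small as we like for deep cells and large $N$. By Chebyshev's inequality, outside an event of small probability each $\xi_i$ lies in
\[
\Xi_i=\{\xi\ne0:V_{r_i(\mathbf u)}\rho(\omega,\xi)\ge\delta/2\}.
\]
This set does not depend on $\mathbf v$, and its expected size is at most $4\delta^{-2}\|F\|_2^2$. So, outside another event of small probability, the sets $\Xi_i$ have size bounded independently of $N$.

Finally, fix $\omega$, $\mathbf u$ and a choice of $\xi_i\in\Xi_i$. Apply to \eqref{relation} a $\Q$-linear functional that does not vanish on the symbol attached to the word occurring once. Each $r_i$ has constant sign on the cell, so we obtain a nontrivial polynomial equation of bounded degree in $\mathbf v$. It holds with probability $O(1/N)$, uniformly in its coefficients. A union bound over the choices of the $\xi_i$ finishes the proof.
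\end{proof}

\begin{claim}\label{cl:unif}
Let $F\in L^2(\mu)$ satisfy $F^{\pret}=0$ and $F\perp\mathcal C$. Let $L_0,\dots,L_k$ be pairwise independent integer linear forms that do not vanish at $v_0$, and let $G_1,\dots,G_k$ be bounded. Then for every cell,
\[
\Lim_N\ \E_{v\in\cell}\int_XT_{L_0(v)}F\prod_{i=1}^kT_{L_i(v)}G_i\,d\mu=0 .
\]
\end{claim}

\begin{proof}
Suppose $\rho\neq0$ for some degree $d\ge1$. Then $\pi F$ correlates with a family $\phi$ whose symbols are nonzero. The correlation persists after we restrict $\phi$ to the set where $\rho(\omega,\xi_\phi(\omega))\ge\delta$, for some $\delta>0$. So $\langle F,\pi^*\phi\rangle\ne0$, which contradicts Claim~\ref{cl:cycle} and $F\perp\mathcal C$. Thus $\rho=0$ in every degree.

Since $F^{\pret}=0$, the spectral theorem shows that almost every $(\pi F)_\omega$ is orthogonal to the functions of degree $0$. By (S2), (S3) and induction on the degree, it is orthogonal to all nilsequences.

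We may assume that the $L_i$ are positive on the cell. Take $Y=CN$, with $C$ so large that their values lie in $[Y]$. The expression in the claim is then
\[
\int_\Omega\E_{v\in\cell}(\pi F)_\omega(L_0(v))\prod_i(\pi G_i)_\omega(L_i(v))\,d\omega .
\]
Approximate $F$ by a bounded function $F'$. In each fiber, split $\pi F'$ into its conditional expectation on the $\sigma$-algebra generated by the nilsequences and a bounded remainder.

All Gowers norms of the remainder vanish, by the inverse theorem \cite{GTZ}. So it contributes nothing, by the generalized von Neumann inequality \cite[Proposition 7.1]{GT}. The conditional expectation has $L^2$ norm at most $\|F-F'\|_2$. It therefore contributes $O(\|F-F'\|_2)$, with a constant depending on the cell, the forms and the $G_i$. Let $F'\to F$.
\end{proof}

\subsection{Finishing the Argument}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[
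C(v)=\int_X\prod_jT_{Q_j(v)}F_j^{\ext}\,d\mu .
\]
By \eqref{rigid}, $C$ is continuous in the product topology away from the zeros of the $Q_j$. Suppose the theorem fails. Then for some $\e>0$, and all integer points $v$ of some open cone around $v_0$,
\begin{equation}\label{fail}
\int_X\prod_jT_{Q_j(v)}F_j\,d\mu\le C(v_0)-3\e .
\end{equation}

The projection onto $\mathcal C$ commutes with $T$, and hence with spectral projections. So we can write $F_1$ as a sum of real functions,
\[
F_1=F_1^{\pret}+F_{\mathrm{neg}}+F_{\mathrm{unif}},
\]
where $F_{\mathrm{neg}}\in\mathcal C$ and $F_{\mathrm{unif}}$ satisfies the hypotheses of Claim~\ref{cl:unif}. Choose a bounded real $F_*$ with $\|F_*-F_{\mathrm{unif}}\|_2\le\e$.

Let $\mathcal G\subset\sG$ be finite and let $\delta>0$. Substitute for $w$ a rational number so close to $0$ in the product topology that the following hold.
\begin{itemize}
\item The elements of $\mathcal G$ specialize to distinct invertible matrices.
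\item For each $g\in\mathcal G$, the point $gv_0$ lies in the cone, is a zero of no $Q_j$, and satisfies $|C(gv_0)-C(v_0)|\le\delta$.
\end{itemize}
After multiplication by a common constant, which does not affect correlations, each $(Q_1^g,Q_2^g,Q_3^g)$ is a good triple.

Apply Claim~\ref{cl:exact} to these triples, with error $\delta$. Take the cells so deep that $F_{\mathrm{neg}}$ contributes at most $\delta$ to each $I_N$, and so narrow that each $g\in\mathcal G$ maps them into the cone. Choose $x\in X$, the residue $a$, and $v\in\cell$ at random. For $g\in\mathcal G$ put
\[
Z_1(g)=T_{Q_1^g(v)}F_*(x),\qquad Z_j(g)=T_{Q_j^g(v)}F_j(x)\quad(j=2,3).
\]
Pass to the limit law given by $\Lim_N$. Subtracting the contributions of $F_1^{\pret}$, $F_{\mathrm{neg}}$ and $F_{\mathrm{unif}}-F_*$ from \eqref{fail}, we get
\[
\E\,Z_1(g)Z_2(g)Z_3(g)\le-2\e+3\delta\qquad(g\in\mathcal G).
\]

Now write $gv=(L(v),L'(v))$. For $u=(1,h)\in\sU$, the form $Q_1^{ug}$ is a fixed constant times $(L+hL')L'$. The factor $L'$ is common to all $u$, so invariance of $\mu$ removes it. The forms $L+hL'$ are pairwise independent for distinct $h$.

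Let $\Psi$ be a polynomial in the variables $Z_1(ug)$ with $u\neq1$ and $ug\in\mathcal G$. By Claim~\ref{cl:unif}, the correlation of $\Psi$ with $T_{Q_1^g(v)}F_{\mathrm{unif}}$ vanishes under $\Lim_N$. By uniform approximation, the same holds for continuous $\Psi$. Since $\|F_*-F_{\mathrm{unif}}\|_1\le\e$, this gives \eqref{mart} for all variables indexed by $\mathcal G$.

Let $\mathcal G$ increase to $\sG$, let $\delta\to0$, and take a limit in law. We obtain a process that satisfies \eqref{mart} and has $c(g)\le-2\e$ for every $g\in\sG$. This contradicts Proposition~\ref{prop:entropy}.
\end{proof}

\appendix
\section{The Diophantine applications}

\subsection{The Equations}

Besides Theorem~\ref{thm:eis}, we record two families covered by Theorem~\ref{thm:rado}. The first was considered for pairs of variables in \cite{Fra}.

\begin{cor}\label{cor:one}
Let $a,b\in\N$ and $d\in\Z\setminus\{0\}$ with $d^2\ne4ab$. If $ab$ or $d^2-4ab$ is a square, then every set of positive upper multiplicative density contains distinct $x,y,z$ with
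\[
ax^2+dxy+by^2=az^2 .
\]
\end{cor}

\begin{cor}\label{cor:two}
Let $\lambda\in\Q\setminus\{0,\pm2\}$ and $\kappa\in\Q_{>0}$. The equation
\[
x^2+\lambda xy+y^2=\kappa^2z^2
\]
is partition regular if and only if $\kappa=1$ or $\kappa^2=\lambda+2$. In those cases it has a solution in distinct elements of every set of positive upper multiplicative density.
\end{cor}

For instance, $x^2+7xy+y^2=9z^2$ is partition regular and $x^2+xy+y^2=4z^2$ is not.

\subsection{Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:rado}]
Condition (3) implies (1), because some color class has positive upper density.

Assume (1). Take a prime $p$ larger than the sum of the absolute values of the coefficients, and use Rado's coloring by the last nonzero digit in base $p$. Divide a monochromatic solution by the largest common power of $p$. Modulo $p$ it becomes a nonzero multiple of a nonzero vector with entries in $\{0,1\}$. So $\mathcal F$ vanishes at that vector modulo $p$, and hence exactly. The vector is not a coordinate vector, since $abc\neq0$. This gives (2).

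Assume (2). The conic is smooth and has a rational point, so it is parametrized by integer binary quadratic forms $(Q_1,Q_2,Q_3)$. The roots of $Q_j$ correspond to the points of the conic on the $j$th coordinate line. They are distinct because the corresponding discriminant is nonzero, and they are rational when it is a square. Two of the forms share no root, because $abc\neq0$. After relabeling, the factorization condition holds.

Suppose that $\sum_j\lambda_jQ_j^k=0$ nontrivially for some $k\geq1$. Then the conic lies in the curve $\lambda_1x^k+\lambda_2y^k+\lambda_3z^k=0$. If some $\lambda_j$ vanishes, this curve is a union of lines, which is impossible. Otherwise it is smooth, hence irreducible. So $k=2$ and $\mathcal F$ is diagonal, contrary to assumption. Thus the triple is good.

The correspondence principle \cite{Ber} gives a multiplicative action and a set $E$ with $\mu(E)=\delta$ and the following property. For $r_1,r_2,r_3\in\N$, the set $\{k:kr_1,kr_2,kr_3\in A\}$ has upper density at least $\int\prod_jT_{r_j}1_E\,d\mu$.

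Put $F=1_E^{\ext}$. By Claim~\ref{cl:exact} it takes values in $[0,1]$ and has mean $\delta$. Put $C(v)=\int\prod_jT_{Q_j(v)}F\,d\mu$. By Theorem~\ref{thm:main}, it suffices to find a rational $v_0$ with $C(v_0)\ge\delta^3-\e/2$ at which the $Q_j$ are distinct, nonzero and of one sign. These last conditions persist in a cone around $v_0$.

Let $v_*$ parametrize the point given by (2). If that point is $(1,1,1)$, then $C(v_*)=\int F^3\,d\mu\ge\delta^3$. By \eqref{rigid}, any $v_0$ close to $v_*$ in the product topology will do, apart from finitely many directions.

Otherwise $Q_i(v_*)=0$ and $Q_j(v_*)=Q_l(v_*)\ne0$ for some ordering $i,j,l$. The zero of $Q_i$ is simple. So there is a rational $v'$ such that at $v=v_*+\tau v'$ we have
\[
Q_i/Q_j=\tau(1+O(\tau)),\qquad Q_l/Q_j=1+O(\tau),
\]
as rational functions of $\tau$. By \eqref{rigid}, there is a finite set of places, including the real one, such that $\|T_rF-F\|_2\le\e/8$ whenever $r$ is close enough to $1$ at those places. Choose $\tau_0\in\Q_{>0}$ of absolute value less than $1$ at each of them. For large $k$,
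\[
C(v_*+\tau_0^kv')\ge\int_XT_{\tau_0}^kF\cdot F^2\,d\mu-\e/4 .
\]
Let $\mathcal I$ be the invariant $\sigma$-algebra of $T_{\tau_0}$. By the mean ergodic theorem and Jensen's inequality, the Ces\`aro limit of the integral is
\[
\int_X\E(F\mid\mathcal I)\,\E(F^2\mid\mathcal I)\,d\mu\ge\int_X\E(F\mid\mathcal I)^3\,d\mu\ge\delta^3 .
\]
So $v_0=v_*+\tau_0^kv'$ works for some large $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:eis} and Corollaries~\ref{cor:one} and~\ref{cor:two}]
In Corollary~\ref{cor:one} the discriminants are $d^2-4ab$, $4a^2$ and $4ab$, and the form vanishes at $(1,0,1)$. In Corollary~\ref{cor:two} they are $\lambda^2-4$, $4\kappa^2$ and $4\kappa^2$, up to a common square factor, and condition (2) reads $\kappa=1$ or $\kappa^2=\lambda+2$. Both forms are nondegenerate, so Theorem~\ref{thm:rado} applies. By the law of cosines, Theorem~\ref{thm:eis} is the case $\kappa=1$, $\lambda=-2\cos\theta$ of Corollary~\ref{cor:two}.
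\end{proof}

\end{document}
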